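\documentclass{article}

\title{Components and Euler Characteristics of Arithmetic\\ Teichm\"uller Curves in Genus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}_2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\PSL}{\mathrm{PSL}_2}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $W_{d^2}[n]$ be the curve of primitive, degree $d$, genus two covers of elliptic curves whose two branch points differ by a point of order $n$. We determine the irreducible components of $W_{d^2}[n]$ and the Euler characteristic of each component, for all $d$ and $n$. In particular we prove the parity conjecture: with four exceptions, $W_{d^2}[n]$ has one component when $n$ is even and two when $n$ is odd. Combined with work of McMullen and Bainbridge, this classifies the Teichm\"uller curves generated by Abelian differentials in genus two and gives the Euler characteristic of every one of them.

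The proof is a descent on the splittings of a surface into two slit tori. It requires no computer verification.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In this paper, a \emph{Teichm\"uller curve} is the projection to the moduli space $\M$ of a closed $\SL\R$-orbit of Abelian differentials. We do not consider curves generated by other quadratic differentials. By work of McMullen \cite{mcspin,mctor,mcdyn}, a Teichm\"uller curve in $\M$ is either a component of a Weierstrass curve $W_D$, the curve generated by the regular decagon, or a component of one of the following loci.

Given $d\geq2$ and $n\geq1$, let $W_{d^2}[n]\subset\mathbb{P}\Omega\M$ consist of the pairs $(X,[\omega])$ such that:
\begin{itemize}
\item $\omega$ is pulled back from an elliptic curve by a map $\pi\colon X\to E$ of degree $d$ which is surjective on $H_1$, and
\item $\omega$ has two simple zeros $z_1,z_2$, and $\pi(z_2)-\pi(z_1)$ has order exactly $n$.
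\end{itemize}
This curve lies on the Hilbert modular surface $X_{d^2}$.

When $n$ is odd, call a Weierstrass point $p$ \emph{integral} if $\pi(p)-\pi(z_1)$ is a multiple of $\pi(z_2)-\pi(z_1)$. The number $N$ of integral Weierstrass points is $0$ or $2$ for $d$ even, and $1$ or $3$ for $d$ odd \cite[\S2]{km}. The \emph{spin} is $\epsilon=0$ if $N\in\{0,3\}$ and $\epsilon=1$ otherwise. It divides $W_{d^2}[n]$ into two closed parts $W^\epsilon_{d^2}[n]$.

\paragraph{Euler characteristics.}

Bainbridge \cite{ba} proved that $\chi(W_D)=-\frac92\chi(X_D)$ for nonsquare $D$, and he found the Euler characteristic of each component of each $W_D$. The decagon curve has Veech group $\Delta(5,\infty,\infty)$ \cite{veech}, so its Euler characteristic is $-4/5$. Our main result treats all the remaining Teichm\"uller curves. Put
$$J(m)=m^2\sum_{r|m}\frac{\mu(r)}{r^2},$$
and recall from \cite[\S2]{ba} that $\chi(X_{d^2})=|\PSL(\Z/d)|/36$, which equals $dJ(d)/72$ when $d>2$.

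\begin{theorem}
\label{thm:main}
For all $d\geq2$ and $n\geq1$, the irreducible components $C$ of $W_{d^2}[n]$ and their orbifold Euler characteristics are as follows.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{|l|l|l|}
\hline
C & \text{range} & -\chi(C)/\chi(X_{d^2})\\
\hline
W_{d^2}[n] & n\text{ even} & 2(d-1)J(n)\\
\hline
W^0_{d^2}[n] & n>1\text{ odd} & \frac12(d-1)J(n)\\
W^1_{d^2}[n] & n>1\text{ odd} & \frac32(d-1)J(n)\\
\hline
W^0_{d^2}[1] & d\geq7\text{ odd} & (d-3)(d-5)/(2d)\\
W^1_{d^2}[1] & d\geq5\text{ odd} & 3(d-1)(d-3)/(2d)\\
\hline
W^0_{d^2}[1] & d\geq4\text{ even} & (d-2)/2\\
W^1_{d^2}[1] & d\geq6\text{ even} & 3(d-2)(d-4)/(2d)\\
\hline
\end{array}$$
\end{theorem}

\begin{remark}
The first five formulas were already known for these loci regarded as possibly reducible curves \cite{ems,kani06,km,du}. The last two were conjectured in \cite{zm,km}. The main point of the theorem is that each locus in the table is a single Teichm\"uller curve.
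\end{remark}

\paragraph{Connected components of $W_{d^2}[n]$.}

The irreducibility statement is known as the \emph{parity conjecture} \cite[Conjecture~1.1]{du}.

\begin{theorem}
\label{thm:parity}
The locus $W_{d^2}[1]$ is empty for $d=2,3$ and irreducible for $d=4,5$. In all other cases, $W_{d^2}[n]$ is irreducible if $n$ is even, and has exactly two components, distinguished by the spin, if $n$ is odd.
\end{theorem}

Duryev \cite{du} proved this for $d\leq5$, for $d$ and $n$ prime with $n>(d^3-d)/4$, and for $d$ prime and $n$ sufficiently large in terms of $d$. Our proof does not use these cases.

\begin{cor}
The Teichm\"uller curves in $\M$ are the components of the curves $W_D$, the decagon curve, and the curves listed in Theorem~\ref{thm:main}.
\end{cor}

\paragraph{Square-tiled surfaces.}

A square-tiled surface with $d$ squares is \emph{primitive} if its monodromy group is a primitive subgroup of $S_d$. The case $n=1$ gives a conjecture of Zmiaikou \cite[Conjecture~1]{zm}.

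\begin{cor}
\label{cor:zm}
For $d\geq7$, the primitive genus two square-tiled surfaces with $d$ squares and two simple zeros form two $\SL\Z$-orbits, with monodromy groups $A_d$ and $S_d$. Their respective sizes are
\begin{align}
\label{eq:odd}
&\tfrac1{24}(d-3)(d-5)J(d) &&\text{and} &&\tfrac18(d-1)(d-3)J(d) &&\text{for $d$ odd,}\\
\label{eq:even}
&\tfrac1{24}d(d-2)J(d) &&\text{and} &&\tfrac18(d-2)(d-4)J(d) &&\text{for $d$ even.}
\end{align}
\end{cor}

\begin{remark}
Duryev shows in \cite{du} that the parity conjecture implies his illumination conjecture for the square-tiling of the modular curve $X(d)$, so that conjecture holds as well. The theorems of Jeffreys and Matheus \cite{jm} on the growth of the genus of these curves and of their orbit graphs assume Theorem~\ref{thm:parity} and Corollary~\ref{cor:zm}, and are now unconditional.
\end{remark}

\paragraph{Outline of proof of Theorem~\ref{thm:parity}.}

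Normalize the period lattice to be $\Z^2$.
\begin{enumerate}
\item Each surface is a connected sum of two tori of areas $d_1+d_2=d$ along a slit, whose holonomy is $K/n$ times a primitive vector. Two further integers $H_1,H_2$ measure the position of the slit in the tori. When $d_1$, $K$ and the $H_i$ are small, they determine the $\SL\Z$-orbit.
\item In \S\ref{sec:moves} we describe two ways of changing the splitting. \emph{Shortening} moves area from one torus to the other, and acts on the slit like a step of the Euclidean algorithm. \emph{Twisting} preserves the areas and depends on an unrestricted integer. By the Chinese remainder theorem it can remove one prime from $K$ or $H_i$ without introducing another.
\item When $n>1$, we show in \S\ref{sec:torsion} that every surface has a splitting with $K\leq2$, and then one with $d_1=1$ and $KH_2\leq2$.
\item When $n=1$, there are fewer twists. In \S\ref{sec:one} we show that the surface is built from two triangles and three thin cylinders, and we use the symmetry among the cylinders to reach $d_1=2$ or $4$.
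\end{enumerate}
Theorem~\ref{thm:main} is then a counting problem, whose open case we settle in \S\ref{sec:euler}.

\paragraph{Notes and references.}

The components of $W_D$ were determined by Hubert and Leli\`evre \cite{hl} when $D$ is the square of a prime, and by McMullen \cite{mcspin} in general. We follow \cite{mcspin} in the plan of choosing an extremal splitting and deriving divisibility relations from its extremality. Lemma~\ref{lem:dehn}, which underlies both of our moves, is the Dehn twist of a slit used by Cheung and Masur \cite{cm}; McMullen's butterfly moves are its analogue for a double zero. The count in \S\ref{sec:euler} uses the flat structure on a leaf of the absolute period foliation, studied in \cite{ems,schmoll,ba,du}. A different approach to the parity conjecture, through divisor classes on $X_{d^2}$, was proposed by Kappes and M\"oller \cite{km}.

\section{Splittings}
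\label{sec:splittings}

This section introduces the numerical invariants of a splitting and describes the directions available to us.

\subsection{Invariants of a splitting}

Let $L=\Z^2\subset\R^2=\C$, and write $a\wedge b=\det(a,b)$. Let $\cS(d,n)$ be the finite set of genus two forms with two simple zeros, area $d$ and absolute period lattice $L$, whose relative period has order $n$ in $\C/L$. We denote such a form simply by $X$. For $n$ odd, $\cS^\epsilon(d,n)$ is the subset of spin $\epsilon$.

The group $\SL\Z$ acts on $\cS(d,n)$, with $-I$ acting trivially. Its orbits $O$ correspond to the components $C$ of $W_{d^2}[n]$. The curve $C$ is uniformized by a subgroup of index $|O|$ in $\PSL\Z$, so
\begin{equation}
\label{eq:chi}
\chi(C)=-|O|/6.
\end{equation}

\begin{definition}
A \emph{splitting} of $X$ is a triple $\sigma=(\Lambda_1,\Lambda_2,v)$ of two lattices and a nonzero vector, such that $[0,v]$ embeds in both tori $\C/\Lambda_i$, and $X$ is obtained by cutting the tori along this segment and regluing crosswise.
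\end{definition}

Every $X\in\cS(d,n)$ has a splitting \cite[Theorem~1.7]{mcdyn}. We have $\Lambda_1+\Lambda_2=L$, the indices $d_i=[L:\Lambda_i]$ add up to $d$, and $v$ is a relative period. Write
$$v=te,\qquad t=K/n,$$
with $e\in L$ primitive. Then $K$ is a positive integer prime to $n$.

A \emph{direction} is a primitive vector $u\in L$, whose sign we choose so that $u\wedge v\geq0$. Define
$$s_i(u)=[L:\Lambda_i+\Z u],\quad w_i(u)=\frac{d_i}{s_i(u)},\quad y(u)=u\wedge e,\quad h(u)=u\wedge v=t\,y(u).$$
Thus $u\wedge\Lambda_i=s_i(u)\Z$, and $w_i(u)u$ is primitive in $\Lambda_i$. The integers $s_1(u)$ and $s_2(u)$ are coprime, and $K$ divides $nh(u)$. Finally put
$$H_i=s_i(e).$$
Then $H_i\mid d_i$ and $\gcd(H_1,H_2)=1$. The slit embeds in $\C/\Lambda_i$ exactly when $tH_i<d_i$.

\begin{definition}
A splitting is \emph{cyclic} if both groups $L/\Lambda_i$ are cyclic, that is, if $\Lambda_i\not\subset pL$ for all primes $p$. A prime is \emph{free for $\Lambda_i$} if it divides $d_i$ but not $H_i$, and \emph{free} if it is free for at least one of the two lattices.
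\end{definition}

All statements about splittings remain true when the indices $1$ and $2$ are exchanged.

\begin{lemma}
\label{lem:spin}
Let $n$ be odd. For a cyclic splitting,
$$N=\begin{cases}
\#\{i: d_i\text{ even}\} & \text{if $K$ is even,}\\
\#\{i: d_i\text{ odd}\}+2\,\#\{i:H_i\text{ even}\} & \text{if $K$ is odd.}
\end{cases}$$
\end{lemma}

\begin{proof}
The hyperelliptic involution acts on each slit torus by $z\mapsto v-z$. The Weierstrass points are therefore the points $(v+\lambda)/2$ with $0\neq\lambda\in\Lambda_i/2\Lambda_i$. Since $n$ is odd, such a point is integral if and only if $\lambda\equiv Ke\pmod{2L}$. The map $\Lambda_i/2\Lambda_i\to L/2L$ is bijective if $d_i$ is odd. Otherwise it has rank one, and its image contains $e$ exactly when $H_i$ is even.
\end{proof}

\subsection{Choice of a direction}

\begin{lemma}
\label{lem:directions}
Fix a cyclic splitting and an integer $y\geq1$. For any direction $u$ with $y(u)=y$ and any prime $p$:
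\begin{itemize}
\item if $p\mid y$, then $p\mid s_i(u)$ if and only if $p\mid H_i$;
\item if $p\nmid y$ and $p\mid H_i$, then $p\nmid s_i(u)$.
\end{itemize}
There is a direction $u$ with $y(u)=y$ which satisfies, independently at each prime $p$, any one of the following conditions that applies to $p$.
\begin{enumerate}
\item[(a)] If $p\nmid y$ and $p$ is free for $\Lambda_i$: $\ord_ps_i(u)$ is a prescribed integer between $1$ and $\ord_pd_i$.
\item[(b)] If $p\nmid y$, unless $p=2$ is free for both lattices: $p\nmid s_1(u)s_2(u)$.
\item[(c)] If $p\mid H_i$ and $\ord_p\gcd(y,d_i)=\ord_pH_i$: $p\nmid w_i(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $f\in L$ with $f\wedge e=1$, and let $A_i,B_i$ be the images of $e,f$ in $L/\Lambda_i\cong\Z/d_i$. Then $\gcd(A_i,d_i)=H_i$ and $B_i$ is prime to $H_i$. The directions in question are $u=xe+yf$ with $\gcd(x,y)=1$, and
$$s_i(u)=\gcd(xA_i+yB_i,\,d_i).$$
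This gives the first two assertions. By the Chinese remainder theorem we may choose $x$ separately modulo a high power of each prime $p\mid yd_1d_2$, subject to $p\nmid x$ when $p\mid y$.

If $p$ is free for $\Lambda_i$, then $A_i$ is a unit at $p$. This gives (a), and shows that $p\mid s_i(u)$ for just one residue of $x$ modulo $p$, which gives (b). In case (c), $A_i$ and $yB_i$ generate the same ideal modulo $p^{\ord_pd_i}$, so $xA_i+yB_i$ vanishes there for some unit $x$.
\end{proof}

Suppose $\gcd(y,H_2)=1$. At each prime $p\nmid y$, impose (a) with $\ord_ps_1(u)=\ord_pd_1$ if $p$ is free for $\Lambda_1$, and impose (b) otherwise. At primes $p\mid y$, impose (c) for $i=1$ when it applies. We call the result a \emph{standard direction} for $y$. It satisfies:
\begin{enumerate}
\item[(S1)] $s_2(u)=1$.
\item[(S2)] $p\nmid w_1(u)$ for every prime $p\nmid yH_1$.
\item[(S3)] $s_1(u)$ is divisible by each prime factor of $\gcd(y,H_1)$, and by each prime $q\nmid y$ which is free for $\Lambda_1$.
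\item[(S4)] $w_1(u)=1$ if $\gcd(y,d_1)=H_1$.
\end{enumerate}

\section{Moves between splittings}
\label{sec:moves}

We now construct new splittings of a fixed surface $X$ from a given one.

\subsection{Dehn twists of the slit}

\begin{lemma}[{cf.\ \cite[\S3]{cm}}]
\label{lem:dehn}
Let $(\Lambda_1,\Lambda_2,v)$ be a splitting of $X$, and let $(a_i,b_i)$ be a basis of $\Lambda_i$ with $0<a_i\wedge v\leq a_i\wedge b_i$. For $k\in\Z$ put
$$v'=v+k(a_1+a_2),\qquad\Lambda_i'=\langle a_i,\;b_i+k(a_1+a_2)\rangle.$$
If $a_i\wedge v'>0$ for $i=1,2$, then $(\Lambda_1',\Lambda_2',v')$ is a splitting of $X$.
\end{lemma}

\begin{proof}
The $i$th slit torus is the union of the parallelogram spanned by $a_i$ and $v$ and a cylinder $C_i$ with core $a_i$ and crossing vector $b_i-v$. The cylinder may have height zero. In that case $b_i-v\notin\Z a_i$, because $v\notin\Lambda_i$.

In $X$, the two parallelograms are glued along their sides parallel to $v$ to form an annulus $Z$. Let $\Gamma$ be the broken line with vertices $\dots,0,a_1,a_1+a_2,2a_1+a_2,\dots$. Then $Z$ is the strip between $\Gamma$ and $\Gamma+v$, modulo translation by $a_1+a_2$. Since $\Gamma+v'=\Gamma+v$ and $a_i\wedge v'>0$, the same strip is tiled by the parallelograms spanned by $v'$ and the edges of $\Gamma$. The new parallelogram with side $a_i$, together with $C_i$, is the torus with lattice $\langle a_i,(b_i-v)+v'\rangle=\Lambda_i'$, cut along an embedded segment $[0,v']$.
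\end{proof}

\begin{definition}
A direction $u$ is \emph{compatible} with a splitting if
$$0<h(u)\leq\min(s_1(u),s_2(u)).$$
\end{definition}

In particular, every direction with $1\leq y(u)\leq n/K$ is compatible. From now on we omit the argument $u$ when the direction is clear.

\subsection{Shortening}

\begin{lemma}
\label{lem:shorten}
Let $u$ be a direction with $0<h<s_1$, and let $j\geq0$ be the integer with $0<h-js_2\leq s_2$. Then $X$ has a splitting with which $u$ is compatible, and for which
$$h'=h-js_2,\quad s_1'=s_1-js_2,\quad w_1'=w_1,\quad s_2'=s_2,\quad w_2'=w_2+jw_1.$$
\end{lemma}

\begin{proof}
If $h\leq s_2$ there is nothing to prove, so let $h>s_2$. The linear forms $a\mapsto u\wedge a$ and $a\mapsto a\wedge v$ have determinant $\pm hd_2$ on $\Lambda_2$. By Minkowski's theorem on linear forms, $\Lambda_2$ has a primitive vector $a_2$ with
$$|u\wedge a_2|<h,\qquad0\leq a_2\wedge v\leq d_2.$$
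If $a_2\wedge v=0$, then $a_2$ is parallel to $v$ and shorter than $v$, which is impossible since the slit is embedded. If $u\wedge a_2=0$, then $a_2\wedge v=w_2h>d_2$, which is also impossible. So $m=|u\wedge a_2|$ is a positive multiple of $s_2$ less than $h$.

Apply Lemma~\ref{lem:dehn} with $a_1=w_1u$ and with the sign $k=\pm1$ for which $k\,u\wedge a_2=-m$. This is allowed because
$$a_1\wedge v'=w_1(h-m)>0,\qquad a_2\wedge v'=a_2\wedge v+w_1m>0.$$
The move lowers $h$ and $s_1$ by $m$, and preserves $w_1$ and $s_2$. Repeat it until $h\leq s_2$. The value of $w_2'$ follows from $d=w_1s_1+w_2s_2$.
\end{proof}

\subsection{Twisting}

Let $u$ be compatible with $\sigma$, put $w=w_1+w_2$, and choose $b_i\in\Lambda_i$ with $u\wedge b_i=s_i$. Lemma~\ref{lem:dehn} with $a_i=w_iu$ gives, for \emph{every} $k\in\Z$, a splitting $\sigma_k$ of $X$:
$$v_k=v+kwu,\qquad\Lambda_{i,k}=\langle w_iu,\;b_i+kwu\rangle.$$
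It has the same $d_i$, $s_i(u)$ and $h(u)$ as $\sigma$. In particular $K_k\mid Ky$, where $y=y(u)$ is computed in $\sigma$. Pairing $nv_k$ with the basis of $\Lambda_{i,k}$ gives
\begin{equation}
\label{eq:twist}
K_kH_{i,k}=\gcd\bigl(w_iKy,\;nv\wedge b_i+kw(ns_i-Ky)\bigr).
\end{equation}

\begin{lemma}
\label{lem:twist}
Let $u$ be compatible with $\sigma$.
\begin{enumerate}
\item Some $\sigma_k$ is cyclic.
\item Some $\sigma_k$ has $K_k=\gcd(K,w)$.
\item Suppose that $\sigma$ is cyclic, and that $p$ is a prime with $p\nmid Kyw_1$ and $\ord_p(ns_2-Ky)<\ord_pH_2$. Then some $\sigma_k$ is cyclic, has the same $K$ and $H_1$, and has $H_2$ replaced by a proper divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a finite set $P$ of primes, choose $k$ prime to $P$ and divisible by a high power of every other prime factor of $Kyd_1d_2$. For $p\notin P$, the $p$-parts of $K$, $H_1$ and $H_2$ are then unchanged, and so is the condition $\Lambda_i\not\subset pL$. It remains to choose $P$ and examine its elements.

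(1) Let $P$ be the set of $p$ such that $pL$ contains one of the lattices. If $\Lambda_2\subset pL$, then $p\mid w_2$, and $p\nmid d_1$ because $\Lambda_1+\Lambda_2=L$. So $p\nmid w$ and $b_2+kwu\notin pL$. The lattice $\Lambda_{1,k}$ has index prime to $p$.

(2) Let $P$ be the set of $p$ with $\ord_pw<\ord_pK$. Such a $p$ does not divide $n$, so the vector $nv_k=Ke+knwu$ is divisible by exactly $p^{\ord_pw}$.

(3) Let $P=\{p\}$. Since $p\mid H_2$ and $p\nmid y$, we have $p\nmid s_2$ by Lemma~\ref{lem:directions}. Hence $p\mid w_2$ and $p\nmid w$. Neither new lattice lies in $pL$, as $p\nmid w_1s_2$. By \eqref{eq:twist}, $p\nmid K_kH_{1,k}$. Finally, $H_2$ divides both $w_2Ky$ and $nv\wedge b_2$, so \eqref{eq:twist} gives $\ord_pH_{2,k}=\ord_p(ns_2-Ky)$.
\end{proof}

\begin{prop}
\label{prop:start}
Every $X\in\cS(d,n)$ has a splitting and a direction $u$ with $w_1=s_2=1$, $0<h\leq1$ and $h<s_1$. In particular it has a splitting with $t\leq1$.
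\end{prop}

\begin{proof}
Start with any splitting, and choose $a\in\Lambda_1$ with $a\wedge e=H_1$. Then $a=w_1(u)u$ for a direction $u$, and $w_1h=tH_1<d_1$, so $h<s_1$. By Lemmas~\ref{lem:shorten} and~\ref{lem:twist}(1), $X$ has a cyclic splitting. For that splitting, a standard direction for $y=H_1$ has $w_1=s_2=1$ and $h=tH_1<d_1=s_1$. Apply Lemma~\ref{lem:shorten} once more.
\end{proof}

\section{Components of $W_{d^2}[n]$ for $n>1$}
\label{sec:torsion}

Throughout this section $n>1$ and $X\in\cS(d,n)$. We first reduce $K$ and then $d_1$.

\subsection{Reduced splittings}

\begin{definition}
A splitting is \emph{reduced} if it is cyclic, has $t<1$, and minimizes $(K,H_1H_2)$ lexicographically among the cyclic splittings of $X$ with the same $d_1$.
\end{definition}

Note that $t\neq1$ because $n>1$. If $t<1$, a direction with $y=1$ is compatible, and twisting along it does not increase $K$. By Lemma~\ref{lem:twist}(1), every splitting with $t<1$ can therefore be replaced by a reduced one with the same $d_1$ and no larger $K$.

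\begin{lemma}
\label{lem:reduced}
A reduced splitting has the following properties.
\begin{enumerate}
\item $K\mid w_1(u)+w_2(u)$ for every compatible $u$, and $\gcd(K,d_1d_2)=1$.
\item $H_1H_2\mid n-K$.
\item If $H_i\geq3$, then every prime $p\leq n/K$ divides $H_i$.
\item If $K\leq2$, then $KH_1H_2\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (1) follows from Lemma~\ref{lem:twist}(2). Suppose a prime $p$ divides both $K$ and $d_1d_2$. After exchanging indices if necessary, $p\mid d_2$ and $p\nmid H_1$. A standard direction for $y=1$ then has $p\mid w_2$ and $p\nmid w_1$, a contradiction.

Now let $1\leq y\leq n/K$ be prime to $H_2$. A standard direction for $y$ is compatible and has $s_2=1$. No prime factor of $H_2$ divides $Kyw_1$, by (1) and (S2). So Lemma~\ref{lem:twist}(3) and minimality give $H_2\mid n-Ky$. The same holds for $H_1$. Taking $y=1$ proves (2), and subtracting gives
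\begin{equation}
\label{eq:yone}
y\equiv1\pmod{H_i}\quad\text{whenever $1\leq y\leq n/K$ and $\gcd(y,H_i)=1$.}
\end{equation}
If $H_i\geq3$, the least prime not dividing $H_i$ is at most $H_i-1$. By \eqref{eq:yone} it exceeds $n/K$, which proves (3).

If $K=1$, then $H_i<n$ by (2), and $y=H_i-1$ in \eqref{eq:yone} rules out $H_i\geq3$. If $K=2$, then $H_i$ is odd. It equals $1$ by (2) when $n=3$, and by (3) when $n\geq5$. As the $H_i$ are coprime, (4) follows.
\end{proof}

\begin{lemma}
\label{lem:three}
Suppose a reduced splitting has $H_1H_2\leq2$ and $t\leq1/2$, or else has $H_1=H_2=1$ and $d_1,d_2$ not both even. Then $K\leq2$.
\end{lemma}

\begin{proof}
There is a direction with $y=H_1$ and $(w_1,w_2)=(1,d_2)$, by (S1) and (S4). Symmetrically, there is one with $y=H_2$ and $(w_1,w_2)=(d_1,1)$. By Lemma~\ref{lem:directions} there is also one with $(w_1,w_2)=(d_1,d_2)$: use (b) with $y=2$ if $2$ is free for both lattices, and with $y=1$ otherwise. Under either hypothesis all three directions are compatible. So $K$ divides $(1+d_2)+(d_1+1)-(d_1+d_2)=2$.
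\end{proof}

\begin{lemma}
\label{lem:free}
Let $q$ be a free prime of a reduced splitting with $K\geq3$. Then either $q\equiv1\pmod K$, or $K=3$, $q=2$ is free for both lattices, and $d_1\equiv d_2\equiv2\pmod4$.
\end{lemma}

\begin{proof}
Say $q$ is free for $\Lambda_1$. We compare directions with $y=1$, imposing the same condition (a) or (b) at every prime other than $q$. If (b) applies at $q$, or if $q^2\mid d_1$, we find two directions with the same $w_2$ and with values of $w_1$ in the ratio $q$. Lemma~\ref{lem:reduced}(1) then gives $q\equiv1\pmod K$. The same argument applies to $\Lambda_2$ if $q$ is free for it.

In the remaining case $q=2$ is free for both lattices and $d_1\equiv d_2\equiv2\pmod4$. The two choices in (a) give directions with $(w_1,w_2)=(a,2b)$ and $(2a,b)$, where $a\mid d_1$. So $K\mid3a$, and $K=3$.
\end{proof}

\subsection{Reduction of the slit}

\begin{prop}
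\label{prop:K}
The surface $X$ has a splitting with $K\leq2$.
\end{prop}

\begin{proof}
Choose a splitting which minimizes $K$ among all splittings of $X$. By Proposition~\ref{prop:start} we may take it to be reduced. Suppose $K\geq3$. Put $y_0=\lceil n/K\rceil$, so that $1<ty_0<1+t<2$. We have:
\begin{enumerate}
\item[$(*)$] In a splitting with this value of $K$, no direction with $y=y_0$ has exactly one of $s_1,s_2$ equal to $1$.
\end{enumerate}
Indeed, shortening along such a direction would give $t'\leq h'=ty_0-1<t$.

We claim that \emph{$y_0$ is prime to $H_1H_2$ and is divisible by every free prime}. If $y_0$ had a factor in common with each $H_i$, then $y_0\geq6$ and one of the $H_i$ would be odd and greater than $1$, contrary to Lemma~\ref{lem:reduced}(3). So we may assume $\gcd(y_0,H_2)=1$. A standard direction for $y_0$ has $s_2=1$, hence $s_1=1$ by $(*)$. By (S3), $\gcd(y_0,H_1)=1$ and every prime which is free for $\Lambda_1$ divides $y_0$. We can now exchange the indices, and the claim follows.

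\medskip\noindent
\emph{Case 1: some $H_i\geq3$.} Since $K$ is prime to $H_i$, Lemma~\ref{lem:reduced}(3) shows that its prime factors exceed $n/K$. So $K\geq y_0$ and $Kt>1$.

A free prime $q$ would satisfy $q\leq y_0\leq K$. By Lemma~\ref{lem:free}, we would have $K=3$ with $2$ free for both lattices. Then $H_i$ would be odd, so $n/K<2$ and $H_i\leq n-3\leq2$, a contradiction. Thus there are no free primes.

A direction with $y=1$ now has $w_1=d_1$ and $w_2=d_2$, so $K\mid d$. By Lemma~\ref{lem:directions}(c), there is a direction $u$ with $y=H_1H_2$ and $w_1=w_2=1$. It satisfies
$$h=tH_1H_2\leq t(n-K)=K(1-t)<K-1.$$
Assume $d_1\leq d_2$. We check that $h<d_2$. If $H_1=1$, this says that the slit is embedded. If $H_1>1$, then $d_2>1$, so $H_2>1$ as there are no free primes. One of $H_1,H_2$ is then odd and at least $3$, so $t>1/2$ by Lemma~\ref{lem:reduced}(3). Hence $h<K/2\leq d/2\leq d_2$.

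Apply Lemma~\ref{lem:shorten} to $u$ with the indices exchanged. We obtain a splitting with which $u$ is compatible, and with
$$h'=h-jd_1>0,\qquad w_1'+w_2'=j+2.$$
Here $j<h<K-1$, so $j+2\leq K$. Let $K'$ be the invariant of this splitting. By Lemma~\ref{lem:twist}(2) and the minimality of $K$, we have $\gcd(K',j+2)\geq K$. Therefore $j+2=K$, and $K$ divides $K'$, which divides $nh'=KH_1H_2-jnd_1$. Since $K$ is prime to $nd_1$, it divides $j=K-2$. This contradicts $K\geq3$.

\medskip\noindent
\emph{Case 2: $H_1H_2\leq2$.} By Lemma~\ref{lem:three}, $t>1/2$, so $y_0=2$. By the claim, $H_1=H_2=1$ and both $d_i$ are powers of $2$. Both are even by Lemma~\ref{lem:three}. Lemma~\ref{lem:free} then gives $K=3$ and $d_1=d_2=2$, and so $n=4$ or $5$.

Let $n=4$. A standard direction for $y=1$ has $(w_1,w_2)=(1,2)$ and $s_2=1$. Formula \eqref{eq:twist} reads
$$K_kH_{2,k}=\gcd(6,\;nv\wedge b_2+3k).$$
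This equals $3$ for $k=0$, so it equals $6$ for $k=1$. As $K_1\mid3$, the splitting $\sigma_1$ has $K_1=3$ and $H_{2,1}=2$. Its lattices have index $2$, so it is cyclic. By Lemma~\ref{lem:directions}, its directions with $y=2$ have $(s_1,s_2)=(1,2)$, contrary to $(*)$.

Let $n=5$. A standard direction for $y=3$ has $(s_1,s_2)=(2,1)$ and $h=9/5$. Shortening gives $d_1'=1$ and $h'=4/5$. So there is a reduced splitting with areas $1$ and $3$ and with invariant $K'\in\{3,4\}$. By Lemma~\ref{lem:reduced}, $K'=4$ and $H_1'H_2'\mid5-4$. This contradicts Lemma~\ref{lem:three}.
\end{proof}

\subsection{Reduction of the area}

\begin{prop}
\label{prop:area}
The surface $X$ has a reduced splitting with $d_1=1$ and $KH_2\leq2$.
\end{prop}

\begin{proof}
Among the splittings with $K\leq2$, take one with $d_1$ minimal. We may assume it is reduced, so that $KH_1H_2\leq2$. Suppose $d_1>1$, and let $q$ be the least prime factor of $d_1$.

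In each case below we choose $y$ prime to $H_2$ so that, by (S3), a standard direction for $y$ has $1=s_2<h<s_1$. Shortening then lowers $d_1$ and gives an invariant $K'$ dividing $nh'$. It suffices to reach $K'\leq2$.

\emph{If $K=2$}, then $H_1=H_2=1$ and $q\geq3$. One of $y=n$ and $y=(n+1)/2$ is prime to $q$. For that $y$ we have $s_1\geq3$, and $h=2$ or $1+1/n$. Thus $nh'=n$ or $1$. Since $K'$ is prime to $n$, we get $K'=1$.

\emph{If $K=1$ and $H_1=2$}, then $n$ is odd by Lemma~\ref{lem:reduced}(2). Take $y=n+1$. Then $s_1$ is even and $nh'=1$.

\emph{If $K=H_1=H_2=1$}, take $y=n+1$ or $n+2$, prime to $q$. Then $s_1\geq q$. We have $h<2$ unless $n=2$ and $y=4$, in which case $h=2$ and $q\geq3$. In all cases $nh'\leq2$.

\emph{If $K=1$ and $H_2=2$}, then $n$ is odd and $H_1=1$. If $q\nmid n+2$, take $y=n+2$, which gives $h<2$ and $nh'=2$. Otherwise $q$ is odd, so $d_1$ is odd, and we take $y=n+4$. Then $h\leq7/3<q\leq s_1$ and $nh'\in\{1,4\}$. Twist the shortened splitting along the same direction to make it cyclic; we still have $K'\mid4$. Lemma~\ref{lem:spin}, applied to the original splitting, gives $N=3$. Applied to the new one, it shows that $K'$ is odd. So $K'=1$.
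\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity} for $n>1$]
Take a splitting as in Proposition~\ref{prop:area}, and use $\SL\Z$ to make $e=(1,0)$. Then $\Lambda_1=L$, and $\Lambda_2$ is generated by $((d-1)/H_2,0)$ and some $(T,H_2)$. A horizontal shear changes $T$ by a multiple of $H_2$. If $H_2=2$, cyclicity allows us to take $T$ odd. So in either case we can make $T=1$, and the orbit of $X$ is determined by $(K,H_2)$.

If $n$ is even, then $K=1$ and $H_2\mid n-1$, so only $(K,H_2)=(1,1)$ occurs. If $n$ is odd, the possibilities are $(1,1)$, together with $(2,1)$ when $d$ is even and $(1,2)$ when $d$ is odd. For each of these pairs the slit embeds, so the triple just described defines a surface in $\cS(d,n)$. By Lemma~\ref{lem:spin}, $(1,1)$ has spin $1$ and the other pair has spin $0$.
\end{proof}

\section{Components of $W_{d^2}[1]$}
\label{sec:one}

In this section $n=1$. A splitting has \emph{type} $(d_1,H_1,H_2)$ if it is cyclic, has $K=1$, and has these invariants. Directions with $y=1$ are compatible with such a splitting.

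\subsection{Shapes}

The vectors $(1,0)$, $(0,-1)$ and $(-1,1)$ give three closed geodesics through the origin of $\C/L$, which cut it into two triangles. Given positive integers $\alpha,\beta,\gamma$, insert along these geodesics cylinders of areas $\alpha,\beta,\gamma$, with crossing vectors in $L$. Each core is primitive, so the crossing vectors are unique modulo the cores. We obtain a surface
$$\Sigma(\alpha,\beta,\gamma)\in\cS(d,1),\qquad d=1+\alpha+\beta+\gamma.$$
We say that $X$ has \emph{shape} $\{\alpha,\beta,\gamma\}$ if it lies in the $\GL\Z$-orbit of this surface. Every permutation of the three vectors is realized in $\GL\Z$, so the order of the entries does not matter. The group $\GL\Z$ also preserves types of splittings. A surface may have many shapes.

For positive integers $\xi,\eta$ with $\xi+\eta=\gamma+1$, the triple
\begin{equation}
\label{eq:shape}
\Lambda_1=\Z\times(\alpha+\eta)\Z,\qquad\Lambda_2=(\beta+\xi)\Z\times\Z,\qquad v=(\xi,\eta)
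\end{equation}
is a splitting of $\Sigma(\alpha,\beta,\gamma)$. To see this, decompose the connected sum as in the proof of Lemma~\ref{lem:dehn}, with $a_1=(1,0)$ and $a_2=(0,-1)$. The cylinders $C_1$ and $C_2$ have areas $\alpha$ and $\beta$. The lines on which the two coordinates sum to $1$ and to $\gamma+1$ cut the annulus $Z$ into two triangles and a cylinder of area $\gamma$.

\begin{lemma}
\label{lem:shapes}
Every $X\in\cS(d,1)$ has a shape. Moreover:
\begin{enumerate}
\item If $X$ has shape $\{\alpha,\beta,\gamma\}$, it has a splitting of type $(\alpha+1,1,\gcd(\beta,\gamma))$. If $\gamma$ is even, it also has one of type $(\alpha+2,\gcd(\alpha,2),\gcd(\beta,\gamma-1))$.
\item If $X$ has a splitting of type $(d_1,H_1,1)$, and $0<y<d_1$ satisfies $\gcd(y,d_1)=H_1$, then $X$ has a shape with entry $d_1-y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose a splitting has a direction $u$ with $w_1=s_2=h=1<s_1$. Complete $u$ to a positive basis of $L$ by a vector of $\Lambda_2$. In this basis $\Lambda_1=\Z\times d_1\Z$, $\Lambda_2=d_2\Z\times\Z$ and $v=(\xi,1)$. Changing the second basis vector by a multiple of $d_2u$, we may assume $0\leq\xi<d_2$, and $\xi\neq0$ because $v\notin\Lambda_2$. By \eqref{eq:shape}, $X$ has shape $\{d_1-1,d_2-\xi,\xi\}$.

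Proposition~\ref{prop:start} provides such a splitting, so shapes exist. For (2), a standard direction for $y$ has $w_1=s_2=1$ and $h=y<d_1=s_1$. Shortening gives a splitting of the above kind with $d_1'=d_1-y+1$. For (1), take $\eta=1$ and $\eta=2$ in \eqref{eq:shape}.
\end{proof}

\begin{lemma}
\label{lem:kill}
Suppose $X$ has a splitting of type $(d_1,H_1,H_2)$, and $d_2$ has a prime factor $q$ smaller than every prime factor of $H_2$. Then $X$ has a splitting of type $(d_1,H_1,1)$.
\end{lemma}

\begin{proof}
Let $p$ be a prime factor of $H_2$. The prime $q$ is free for $\Lambda_2$. Modify the conditions defining a standard direction for $y=1$ by imposing $\ord_qs_2=1$ at $q$. This gives a compatible direction with $s_2=q$ and $p\nmid w_1$. Since $ns_2-Ky=q-1$ is prime to $p$, Lemma~\ref{lem:twist}(3) replaces $H_2$ by a proper divisor. The hypothesis persists, so we can repeat until $H_2=1$.
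\end{proof}

\begin{lemma}
\label{lem:pair}
Let $X$ have shape $\{\alpha,\beta,\gamma\}$. If $\beta$ and $\gamma$ are both odd, then $X$ has a splitting of type $(\alpha+1,1,1)$. If both are even, then $X$ has a splitting of type $(\alpha+2,\gcd(\alpha,2),1)$.
\end{lemma}

\begin{proof}
If both are odd, the first splitting of Lemma~\ref{lem:shapes}(1) has $d_2$ even and $H_2$ odd. Apply Lemma~\ref{lem:kill} with $q=2$.

If both are even, we can use the second splitting of Lemma~\ref{lem:shapes}(1) with $\beta$ and $\gamma$ in either order. We get two splittings with $d_2=\beta+\gamma-1$, in which $H_2$ takes the values
$$H'=\gcd(\beta,\gamma-1)\quad\text{and}\quad H''=\gcd(\gamma,\beta-1).$$
These are coprime divisors of $d_2$. If either is $1$ we are done. Otherwise let $q$ be the least prime factor of $H'H''$, say $q\mid H''$. Then Lemma~\ref{lem:kill} applies to the splitting with $H_2=H'$.
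\end{proof}

\subsection{Classification}

\begin{lemma}
\label{lem:unique}
For fixed $d$, a splitting of type $(2,1,1)$ or $(4,2,1)$ is determined by its type up to $\SL\Z$. A splitting of type $(3,1,1)$ is determined up to $\GL\Z$.
\end{lemma}

\begin{proof}
Normalize $v=(1,0)$, and write $\Lambda_i=\langle(d_i/H_i,0),(T_i,H_i)\rangle$. For type $(m,1,1)$, shear so that $T_1=0$. Further shears by multiples of $m$ preserve $\Lambda_1$, so only the class of $T_2$ modulo $\gcd(m,d_2)$ matters. This class is a unit, because $\Lambda_1+\Lambda_2=L$. It is unique for $m=2$. For $m=3$ it is unique up to sign, and reflection in the horizontal axis reverses the sign.

For type $(4,2,1)$, shear so that $T_2=0$. Cyclicity then forces $\Lambda_1=\langle(2,0),(1,2)\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity} for $n=1$]
Every $X\in\cS(d,1)$ has a shape, so $\cS(d,1)$ is empty for $d\leq3$. Let $d\geq4$, and order a shape of $X$ so that $\beta\equiv\gamma\pmod2$. Then $\alpha\equiv d-1\pmod2$.

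Lemma~\ref{lem:pair} gives a splitting of type $(d_1,H_1,1)$. If $d$ is even, then $H_1=1$, and we apply Lemma~\ref{lem:shapes}(2) with $y=d_1-1$. If $d$ is odd, then $d_1\geq3$ and $H_1=\gcd(d_1,2)$, and we apply it with $y=d_1-2$. We obtain a new shape $\{\alpha,\beta,\gamma\}$ with $\alpha\in\{1,2\}$ and $\alpha\equiv d-1\pmod2$. So again $\beta\equiv\gamma\pmod2$. A second application of Lemma~\ref{lem:pair} gives a splitting of type
$$(2,1,1),\quad(3,1,1)\quad\text{or}\quad(4,2,1).$$

Suppose the type is $(3,1,1)$. Then $d\geq5$, as the slit is embedded. The surface $\Sigma(2,1,d-4)$ also has a splitting of this type, so $X$ has shape $\{1,2,d-4\}$ by Lemma~\ref{lem:unique}. Now use Lemma~\ref{lem:shapes}(1). If $d$ is odd, the ordering $(1,2,d-4)$ gives type $(2,1,1)$. If $d$ is even, the ordering $(2,1,d-4)$ gives type $(4,2,1)$.

By Lemma~\ref{lem:unique} there are therefore at most two orbits. Type $(2,1,1)$ occurs for all $d\geq4$, on $\Sigma(1,1,d-3)$. Type $(4,2,1)$ requires $d_2\geq2$, and it occurs for all $d\geq6$, on $\Sigma(2,d-5,2)$ or, for odd $d$, on a surface in its orbit by Lemma~\ref{lem:pair}. By Lemma~\ref{lem:spin} the first type has $N\in\{0,1\}$ and the second has $N\in\{2,3\}$, so they lie in different orbits, of opposite spin.
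\end{proof}

\section{Euler characteristics of the components}
\label{sec:euler}

By Theorem~\ref{thm:parity} and \eqref{eq:chi}, it remains to count the surfaces with given invariants. Most cases are known.

\begin{theorem}[\cite{ems,kani06,km,du}]
\label{thm:known}
For $d,n\geq2$,
$$|\cS(d,n)|=\tfrac13(d-1)\,|\PSL(\Z/d)|\,J(n),$$
and when $n$ is odd, one quarter of these surfaces have spin $0$. For odd $d\geq3$, the sizes of $\cS^0(d,1)$ and $\cS^1(d,1)$ are given by \eqref{eq:odd}.
\end{theorem}

For the statements in this form, see \cite[\S1]{du} and \cite[Theorem~1.1]{km}. We supply the remaining case.

\begin{prop}
\label{prop:even}
For even $d\geq4$, the sizes of $\cS^0(d,1)$ and $\cS^1(d,1)$ are given by \eqref{eq:even}.
\end{prop}

\begin{proof}
Write $J=J(d)$ and $E=\C/L$. We use the following description of the absolute period leaf, from \cite[\S\S7, 10]{ba} and \cite{du}. The genus two forms with area $d$ and period lattice $L$, together with finitely many nodal forms, make up a compact Riemann surface $\A$. The relative period is a flat coordinate on $\A$, and it defines a branched cover $\delta\colon\A\to E/{\pm1}$ which is unramified away from the $2$-torsion points. The fiber $\delta^{-1}(0)$ consists of:
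\begin{itemize}
\item the points of $\cS(d,1)$, with local degree $2$;
\item the forms with a double zero, with local degree $3$;
\item the forms with a separating node, one for each unordered pair $\{\Lambda_1,\Lambda_2\}$ with $\Lambda_1+\Lambda_2=L$ and $d_1+d_2=d$, with local degree $1$;
\item the forms with a nonseparating node, with local degree $1$.
\end{itemize}
The last three sets are the fibers of the curves $W_{d^2}$, $P_{d^2}$ and $S^2_{d^2}$ of \cite{ba} over the modular curve. Their sizes are $-6$ times the Euler characteristics computed there, namely $\frac38(d-2)J$, $\frac1{24}(5d-6)J$ and $\frac12J$. Theorem~\ref{thm:known} with $n=3$ gives $\deg\delta=\frac13d(d-1)J$. Counting the fiber over $0$ with multiplicity, we get
\begin{equation}
\label{eq:total}
|\cS(d,1)|=\tfrac16(d-2)(d-3)J.
\end{equation}

Since $d$ is even, each smooth form in $\A$ is the pullback of $dz$ by a unique map $\pi\colon X\to E$ which sends two Weierstrass points to each point of order two; see \cite[Proposition~2.2]{kani03} or \cite[Proposition~2.1]{km}. The branch points of $\pi$ are opposite, so they define a point of $E/{\pm1}$. This gives a holomorphic map $\psi\colon\A\to E/{\pm1}$ with $\delta=2\psi$. Hence $\deg\psi=\frac1{12}d(d-1)J$, and $\psi$ has the same local degrees as $\delta$ on $\delta^{-1}(0)$.

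A point of $\delta^{-1}(0)$ lies in $\psi^{-1}(0)$ exactly when no Weierstrass point has the same image in $E$ as the zeros, both being taken as limits if the form is nodal. In $\cS(d,1)$ this is the condition $\epsilon=0$. It fails at a double zero, which is itself a Weierstrass point. It also fails at a nonseparating node, into which two Weierstrass points collide along with the zeros. At a separating node the Weierstrass points become the points of order two of the tori $\C/\Lambda_i$, so the condition holds exactly when $d_1$ and $d_2$ are odd. Thus
\begin{equation}
\label{eq:psi}
\tfrac1{12}d(d-1)J=2\,|\cS^0(d,1)|+\tfrac12M(d/2),
\end{equation}
where $M(k)$ is the number of ordered pairs of sublattices which generate $L$ and have odd indices with sum $2k$.

Without the condition that they generate $L$, the number of such pairs is
$$\sum_{\substack{0<a<2k\\ a\text{ odd}}}\sigma_1(a)\sigma_1(2k-a)=\sum_{\substack{r|k\\ k/r\text{ odd}}}r^3,$$
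where $\sigma_1$ is the sum of divisors. This identity is Legendre's formula for sums of eight triangular numbers, combined with his formula for sums of four; see \cite{orw}. Sort the pairs by the lattice they generate, which has odd index. With $\zeta_o(s)=(1-2^{-s})\zeta(s)$, we obtain
$$\zeta_o(s)\zeta_o(s-1)\sum_{k\geq1}M(k)k^{-s}=\zeta_o(s)\zeta(s-3).$$
So $M(k)=k^3\prod(1-p^{-2})$, the product being over the odd primes dividing $k$. That is, $M(d/2)=dJ/6$. Now \eqref{eq:psi} gives $|\cS^0(d,1)|=\frac1{24}d(d-2)J$, and \eqref{eq:total} gives $|\cS^1(d,1)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:parity}, the components are the curves $W_{d^2}[n]$ with $n$ even and the nonempty curves $W^\epsilon_{d^2}[n]$ with $n$ odd. Substitute the counts of Theorem~\ref{thm:known} and Proposition~\ref{prop:even} into \eqref{eq:chi}, and divide by $\chi(X_{d^2})=|\PSL(\Z/d)|/36$.
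\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zm}]
An intermediate cover of a genus two square-tiled surface is a torus, so the primitive surfaces in question are exactly the elements of $\cS(d,1)$. We have determined the orbits and their sizes, and only the monodromy groups remain.

In the three directions used to construct $\Sigma(\alpha,\beta,\gamma)$, the monodromy consists of single cycles of lengths $d-\alpha$, $d-\beta$ and $d-\gamma$. This is visible in the horizontal direction from \eqref{eq:shape} with $\eta=1$, and follows in the others by symmetry. These cycles generate the monodromy group. By Lemmas~\ref{lem:spin} and~\ref{lem:shapes}(1), $N$ is the number of even entries in the shape. So the group lies in $A_d$ exactly when $\epsilon=0$, and the two orbits are represented by $\Sigma(1,1,d-3)$ and $\Sigma(2,2,d-5)$.

The monodromy groups of these two surfaces are primitive and contain a $3$-cycle and a $5$-cycle respectively. For $d\geq8$ they contain $A_d$ by Jordan's theorem. For $d=7$ the same holds, since the only primitive groups of degree $7$ with order divisible by $5$ are $A_7$ and $S_7$.
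\end{proof}

\end{document}
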